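\documentclass[a4paper, reqno, 12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
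\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Positive bases and total positivity]{Positive bases and the topology of totally nonnegative cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moment map identifies the nonnegative part of a projective toric variety with the polytope that indexes its monomials. We prove that such a homeomorphism exists when the monomials are replaced by any positive basis, such as a theta basis or a simply-laced dual canonical basis. The proof uses no group action and no recognition theorem for manifolds.

As an application, we show that the totally nonnegative part of a projective cluster variety is a closed ball, for every cluster algebra of full rank with a reddening sequence. Its natural strata form a regular CW complex in finite type, but not in general. We also identify simply-laced totally nonnegative flag varieties with string polytopes, in such a way that closed cells and totally nonnegative Springer fibers become unions of faces.
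\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Positive bases and polytopes}
Lusztig \cite{Lu94} founded the theory of total positivity on the positivity properties of canonical bases. Many of the resulting spaces have since turned out to be closed balls. The model case is that of a projective toric variety, whose nonnegative part is homeomorphic to its moment polytope \cite[\S4.2]{Fu}. In this paper we show that the positivity of the basis is by itself enough to give the same conclusion.

A \emph{positive basis} is a family of Laurent polynomials $b_m$, $m\in\BZ^n$, with nonnegative integer coefficients, nonnegative structure constants and leading terms $z^m$, which contains $1,z_1,\dots,z_n$. Following Gross, Hacking, Keel and Kontsevich \cite{GHKK}, we call a rational polytope $P\subset\BR^n$ \emph{positive} if the spaces $R_d=\operatorname{span}\{b_m\mid m\in dP\}$ form a graded ring $R$. The totally nonnegative part $X_{\ge0}$ of $X=\Proj R$ is the closure of the image of $\BR^n_{>0}$. Our main result is the following.

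\begin{thmintro}[Theorem~\ref{thm:main}]\label{thm:A}
Let $P$ be a positive polytope for a positive basis. Then there is a homeomorphism $X_{\ge0}\to P$ that carries the common zero set of any family of basis elements of $R$ onto a union of faces. In particular, $X_{\ge0}$ is a closed ball.
\end{thmintro}

Earlier ball and regularity theorems treat one family of spaces at a time. Hersh \cite{He} proved the Fomin--Shapiro conjecture by a sequence of collapses. Galashin, Karp and Lam proved that the totally nonnegative Grassmannian is a ball using a contractive flow \cite{GKL1}. They then proved the regularity theorem for flag varieties using affine flag varieties and the Poincar\'e conjecture \cite{GKL2}. Bao and He extended that theorem to Kac--Moody groups \cite{BH22}. In \cite{BH24}, which is our starting point, they used acyclic matchings to reduce partial flag varieties to full ones, and to show that totally nonnegative Springer fibers are contractible. Recent results concern wonderful compactifications \cite{EK,HX} and the $m=4$ amplituhedron \cite{La26}. The closest in spirit to our work are \cite{PSW,RW}, where positivity of coefficients is used to map a polytope onto each closed cell. Those maps are not injective in general.

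Our new ingredient is a convexity property that comes from the structure constants. For $x\in\BR^n_{>0}$ and rational $q\in P$, consider the growth rate
\[
h(x,q)=\lim_{d\to\infty}\tfrac1d\log b_{dq}(x).
\]
For monomials this is the bilinear pairing $\<\log x,q\>$. In general it is not bilinear, but we show that one can still take midpoints in either variable (Propositions~\ref{prop:points} and~\ref{prop:indices}). Hence $h$ has a good theory of Legendre transforms, and the ``gradient map'' of a generic convex function is the desired homeomorphism.

Several of the tools are borrowed. The definition of $h$ is modeled on the Chebyshev transform of Witt Nystr\"om \cite{WN}. Legendre transforms built from valuations of theta functions appear in work of Li \cite{Li}. The midpoint properties are a form of the nonnegative cross-curvature condition of optimal transport, whose relation to convexity of the class of potentials is due to Figalli, Kim and McCann \cite{FKM}. Proposition~\ref{prop:points} rests on a Perron--Frobenius argument, akin to Strassen's duality for asymptotic spectra \cite{St}. The genericity argument follows the Baire category proof of Asplund's averaging theorem \cite{FZZ}.

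\subsection{Cluster varieties and flag varieties}
Cluster algebras were designed as a general framework for total positivity; see \cite{Fo}. Compactified cluster varieties are among the expected examples of positive geometries \cite{ABL}, and Lam \cite[Problem~1]{La22} asks for the topology of such spaces. To our knowledge, the answer for cluster varieties was known only for special families: those coming from Lie theory, and certain spaces whose nonnegative part is that of a toric variety \cite{ALS,AFPST}.

Let $\CU$ be an upper cluster algebra of full rank that admits a reddening sequence. This covers, for example, all acyclic seeds of full rank and all braid varieties \cite{CGGLSS}. Let $\overline\CU\subset\CU$ be the subalgebra in which the frozen variables are not inverted. We define \emph{projective cluster varieties} in \S\ref{sec:ball}. They include $\Proj\overline\CU$ when $\overline\CU$ is positively graded. They also include every normal compactification of $\Spec\CU$ by an ample divisor along whose components the cluster volume form has poles.

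\begin{thmintro}[Theorem~\ref{thm:cluster}]
The totally nonnegative part of a projective cluster variety is a closed ball. The totally nonnegative part of $\Spec\overline\CU$ is homeomorphic to a convex polyhedral cone.
\end{thmintro}

The regularity theorem, on the other hand, does not hold in this generality. Stratify $X_{\ge0}$ according to which theta functions vanish.

\begin{thmintro}[\S\ref{sec:example} and Theorem~\ref{thm:regular}]
For a projective cluster variety of finite type, the strata form a regular CW complex. There is a projective cluster variety with two mutable variables for which they do not.
\end{thmintro}

Finally we return to the spaces studied in \cite{BH24}.

\begin{thmintro}[Theorem~\ref{thm:flag}]
For a simply-laced group, the totally nonnegative flag variety is homeomorphic to any string polytope of a regular dominant weight, in such a way that every closed cell, and hence every totally nonnegative Springer fiber, is a union of faces.
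\end{thmintro}

Polyhedral models for positroid varieties have been studied in \cite{CEH}. Theorem~\ref{thm:A} also gives a short proof of Hersh's theorem for simply-laced groups; see Remark~\ref{rem:FS}.

\section{Positive bases}

\subsection{Definitions}
Let $M=\BZ^n$, with standard basis $e_1,\dots,e_n$, and fix a total order on $M$ compatible with addition. The \emph{leading term} of a Laurent polynomial in $z_1,\dots,z_n$ is its term with the largest exponent. We write $T_{>0}=\BR^n_{>0}$.

\begin{defi}
A \emph{positive basis} is a family $\{b_m\}_{m\in M}$ in $\BZ[z_1^{\pm1},\dots,z_n^{\pm1}]$ such that
\begin{itemize}
\item[(B1)] $b_m$ has nonnegative coefficients and leading term $z^m$;
\item[(B2)] each product $b_mb_{m'}$ is a finite nonnegative linear combination of the $b_k$;
\item[(B3)] $b_0=1$ and $b_{e_i}=z_i$ for all $i$.
\end{itemize}
\end{defi}

The $b_m$ form a basis of an $\BR$-algebra $\CA$. Let $\CA_+$ be the set of their nonnegative linear combinations. Comparing leading terms, we see that
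\begin{equation}\label{eq:lead}
b_mb_{m'}-b_{m+m'}\in\CA_+,
\end{equation}
and that this difference involves only $b_k$ with $k<m+m'$.

\begin{defi}
Let $P\subset\BR^n$ be a nonempty rational convex polytope, of any dimension. For $d\ge0$, let $R_d$ be the span of the $b_m$ with $m\in dP\cap M$. We call $P$ \emph{positive} if $R_dR_{d'}\subset R_{d+d'}$ for all $d,d'$.
\end{defi}

Until the end of \S\ref{sec:proof} we fix a positive basis and a positive polytope $P$. Put $R=\bigoplus_{d}R_d$ and $X=\Proj R$. The ring $R$ has a basis $\{b_\gamma\}$ indexed by the monoid
\[
\Gamma=\{(m,d)\in M\times\BZ_{\ge0}\mid m\in dP\},
\]
where $b_{(m,d)}$ is the element $b_m$ of $R_d$.

\subsection{The totally nonnegative part}
Evaluation defines a map $\pi:T_{>0}\to X(\BR)$. Let $X_{\ge0}$ be the closure of its image in the Hausdorff topology. The \emph{support} of $\xi\in X_{\ge0}$ is
\[
\supp\xi=\{\gamma\in\Gamma\mid b_\gamma\text{ does not vanish at }\xi\}.
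\]
A \emph{stratum} is the set of all points with a given support. Put
\[
X_\xi=\{\eta\in X_{\ge0}\mid\supp\eta\subset\supp\xi\},
\]
and let $P_\xi$ be the union of the faces $Q$ of $P$ such that every $(m,d)\in\Gamma$ with $m\in dQ$ lies in $\supp\xi$. The sets $X_\xi$ are closed, and the common zero set in $X_{\ge0}$ of any family of $b_\gamma$'s is a union of such sets. The following is therefore a precise form of Theorem~\ref{thm:A}.

\begin{thm}\label{thm:main}
There is a homeomorphism $\mu:X_{\ge0}\to P$ such that $\mu(X_\xi)=P_\xi$ for all $\xi\in X_{\ge0}$.
\end{thm}

The proof occupies \S\ref{sec:pairing} and \S\ref{sec:proof}. We begin with a normalization. Replacing $P$ by $kP$ replaces $R$ by a Veronese subring, and does not change $X_{\ge0}$. It preserves the sets $X_\xi$ and dilates the sets $P_\xi$, because $b_\gamma^k$ is a positive combination of basis elements of the Veronese subring, one of which is $b_{k\gamma}$. So we may and do assume that $\Gamma$ is generated in degree one.

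Let $A=P\cap M$. By \eqref{eq:lead} and triangularity, $R$ is generated by the $b_{(a,1)}$ with $a\in A$. Put
\[
N=\sum_{a\in A}b_a,\qquad \beta_\gamma=b_m/N^d\quad\text{for }\gamma=(m,d)\in\Gamma.
\]
We write $\beta_a=\beta_{(a,1)}$. The functions $\beta_a$ identify $X_{\ge0}$ with a compact subset of the standard simplex in $\BR^A$. Each $\beta_\gamma$ is a polynomial in them. Since $N^d-b_m\in\CA_+$ by \eqref{eq:lead}, it is a continuous function $X_{\ge0}\to[0,1]$.

\subsection{A toric cover}
For $v\in\BZ^n$ and a Laurent polynomial $F$, let $\val_v(F)$ be the minimum of $\<v,m\>$ over the exponents $m$ of $F$. For $x\in T_{>0}$ and $\e>0$, write $\e^vx=(\e^{v_1}x_1,\dots,\e^{v_n}x_n)$. The next lemma uses the auxiliary toric variety of \cite{PSW}.

\begin{lem}\label{lem:toric}
Let $\xi\in X_{\ge0}$.
\begin{enumerate}
\item Let $\xi_k\to\xi$ in $X_{\ge0}$ and $\delta>0$. If $k$ is large, then $\beta_\gamma(\xi_k)\ge e^{-\delta d}\beta_\gamma(\xi)$ for all $\gamma=(m,d)\in\Gamma$.
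\item There is $c>0$ such that $\beta_\gamma(\xi)\ge c^d$ for all $\gamma=(m,d)\in\supp\xi$.
\item There is $v\in\BZ^n$ such that $\supp\xi=\{(m,d)\in\Gamma\mid\val_v(b_m)=d\val_v(N)\}$. Conversely, for any $v\in\BZ^n$ and $x\in T_{>0}$, this set is the support of $\lim_{\e\to0}\pi(\e^vx)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the set of exponents of $N$, and let $Y\subset[0,1]^E$ be the closure of the set of points $(x^{m}/N(x))_{m\in E}$ with $x\in T_{>0}$. If $(m,d)\in\Gamma$, then every exponent of $b_m$ is an exponent of $N^d$. So $\beta_{(m,d)}$ is a homogeneous polynomial of degree $d$ in the coordinates of $Y$, with nonnegative integer coefficients. These polynomials define a continuous surjection $Y\to X_{\ge0}$.

If (1) fails for infinitely many $k$, lift these $\xi_k$ to points $y_k\in Y$ and pass to a subsequence converging to a point $y$, which lies over $\xi$. For large $k$ we have $y_k\ge e^{-\delta}y$ in every coordinate, a contradiction. In (2), take for $c$ the smallest nonzero coordinate of a lift of $\xi$. Finally, a lift of $\xi$ is a point of the projective toric variety of $E$. Its nonzero coordinates are thus those indexed by a face of the convex hull of $E$, that is, by the minimizers of some $\<v,\cdot\>$. This gives the first statement of (3), and the second is clear.
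\end{proof}

\section{A pairing between points and indices}\label{sec:pairing}

\subsection{Growth rates}
By a \emph{representation} of $q\in\BR^n$ we mean a finite expression $q=\sum t_in_i$ with $t_i>0$ and $n_i\in M$. We use the following version of Fekete's lemma.

\begin{lem}\label{lem:fekete}
Let $f:M\to\BR$ be subadditive, and let $\hat f(q)$ be the infimum of $\sum t_if(n_i)$ over all representations of $q$. Then $\hat f$ is finite, convex, positively homogeneous and continuous, and $\hat f\le f$ on $M$. If $d_k\to\infty$ and $m_k/d_k\to q$ with $m_k\in M$, then $f(m_k)/d_k\to\hat f(q)$.
\end{lem}

\begin{proof}
Subadditivity gives $|f(m)|=O(1+|m|)$. Given a representation of $q$, we can write
\begin{equation}\label{eq:round}
m_k=\sum_i\lfloor d_kt_i\rfloor n_i+m'_k,\qquad |m'_k|=o(d_k).
\end{equation}
Hence $\limsup f(m_k)/d_k\le\hat f(q)$, and in particular $\hat f$ is finite. By its definition, $\hat f$ is convex and positively homogeneous, and $\hat f\le f$. So it is continuous, and $f(m_k)/d_k\ge\hat f(m_k/d_k)\to\hat f(q)$.
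\end{proof}

For $x\in T_{>0}$, the function $f_x(m)=\log b_m(x)$ is subadditive by \eqref{eq:lead}. We define
\[
h(x,q)=\hat f_x(q).
\]
By (B1), we have $h(x,q)\ge\<\log x,q\>$.

\begin{lem}\label{lem:separate}
If $q\ne q'$, then the function $h(\cdot,q)-h(\cdot,q')$ on $T_{>0}$ is not constant.
\end{lem}

\begin{proof}
Consider the finitely many vectors $m-m'$, where $m\in\{\pm e_1,\dots,\pm e_n\}$ and $m'\ne m$ is an exponent of $b_m$. They are positive for the total order, so their convex hull does not contain $0$. Hence there is a nonempty open set of $v\in\BR^n$ that pair positively with all of them. Choose such a $v$ with $\<v,q-q'\>\ne0$, and let $\log x_t=tv$. As $t\to\infty$, we have $\log b_m(x_t)=t\<v,m\>+o(1)$ for $m=\pm e_i$. Representing $q$ by these vectors gives
\[
t\<v,q\>\le h(x_t,q)\le t\<v,q\>+o(1).
\]
The same holds for $q'$, so the difference is unbounded.
\end{proof}

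\subsection{Interpolating between points}
For the monomial basis, the point $p$ in the next proposition is the weighted geometric mean of $x$ and $x'$. In general it depends on $q$.

\begin{prop}\label{prop:points}
Let $x,x'\in T_{>0}$, $0<s<1$ and $q\in\BR^n$. There is $p\in T_{>0}$ such that
\[
b_m(p)\le b_m(x)^{1-s}b_m(x')^s\quad\text{for all }m\in M,
\]
and such that the resulting inequality $h(p,\cdot)\le(1-s)h(x,\cdot)+sh(x',\cdot)$ is an equality at $q$.
\end{prop}

\begin{proof}
Let $\phi$ be the linear functional on $\CA$ with $\phi(b_m)=b_m(x)^{1-s}b_m(x')^s$. By (B2) and H\"older's inequality, $\phi(b_mb_{m'})\le\phi(b_m)\phi(b_{m'})$. Therefore
\[
\phi(FG)\le\phi(F)\phi(G)\quad\text{for all }F,G\in\CA_+.
\]
Put $\psi=(1-s)h(x,\cdot)+sh(x',\cdot)$, so that $\phi(b_m)\ge e^{\psi(m)}$.

\smallskip
(a) {\it For each $m\in M$ there is an algebra homomorphism $\chi:\CA\to\BR$ such that $0\le\chi\le\phi$ on $\CA_+$ and $\chi(b_m)\ge e^{\psi(m)}$.}
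\smallskip

Let $\CK$ be the set of linear functionals $L$ on $\CA$ such that
\[
L(1)=1,\qquad 0\le L(FG)\le\phi(F)L(G)\quad\text{for all }F,G\in\CA_+.
\]
Its elements satisfy $0\le L\le\phi$ on $\CA_+$. So $\CK$ is convex, and compact for pointwise convergence.

Write $b=b_m$ and $\rho=\lim_j\phi(b^j)^{1/j}=\inf_j\phi(b^j)^{1/j}$. Since $\phi(b^j)\ge\phi(b_{jm})\ge e^{j\psi(m)}$, we have $\rho\ge e^{\psi(m)}$. For $0<t<1/\rho$, the series $L_t(G)=\sum_{j\ge0}t^j\phi(b^jG)$ converges, and
\[
L_t/L_t(1)\in\CK,\qquad L_t(G)-tL_t(bG)=\phi(G),\qquad L_t(1)\ge(1-t\rho)^{-1}.
\]
Letting $t\to1/\rho$, we see that the compact convex set $\CK_0=\{L\in\CK\mid L(b\,\cdot)=\rho L\}$ is nonempty.

List the basis of $\CA$ as $F_1,F_2,\dots$. Suppose that we have a nonempty set $\CK_{j-1}\subset\CK_0$ cut out by conditions $L(F_i\,\cdot)=\rho_iL$ for $i<j$. Since $\CA$ is commutative,
\[
L\mapsto L\big((1+F_j)\,\cdot\big)/L(1+F_j)
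\]
is a continuous map from $\CK_{j-1}$ to itself. By the Schauder--Tychonoff theorem it has a fixed point. This point satisfies $L(F_j\,\cdot)=\rho_jL$ for some $\rho_j$, and adding this condition defines a nonempty set $\CK_j$. Any $\chi\in\bigcap_j\CK_j$ is multiplicative and has $\chi(b)=\rho$. This proves (a).

Now choose $m_k\in M$ and $d_k\to\infty$ with $m_k/d_k\to q$, and let $\chi_k$ be given by (a) for $m_k$. After passing to a subsequence, $\chi_k$ converges pointwise to a homomorphism $\chi$ with $0\le\chi\le\phi$ on $\CA_+$. For any representation $q=\sum t_in_i$, it follows from \eqref{eq:lead} and \eqref{eq:round} that
\[
e^{\psi(m_k)}\le\chi_k(b_{m_k})\le\phi(b_{m'_k})\prod_i\chi_k(b_{n_i})^{\lfloor d_kt_i\rfloor}.
\]
Taking $d_k$-th roots and passing to the limit, we obtain
\begin{equation}\label{eq:chi}
e^{\psi(q)}\le\prod_i\chi(b_{n_i})^{t_i}.
\end{equation}
Every element of $M$ occurs in some representation of $q$, so $\chi(b_m)>0$ for all $m$. By (B3), the point $p=(\chi(z_1),\dots,\chi(z_n))$ lies in $T_{>0}$. Any $F\in\CA$ becomes a polynomial in the $z_i$ after multiplication by a monomial, so $\chi(F)=F(p)$. Thus $b_m(p)\le\phi(b_m)$ for all $m$, and $h(p,\cdot)\le\psi$ by Lemma~\ref{lem:fekete}. Finally, \eqref{eq:chi} says that $h(p,q)\ge\psi(q)$.
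\end{proof}

\subsection{Interpolating between indices}
We call $r\in P$ a \emph{subgradient} of a function $\Phi:T_{>0}\to\BR$ at $x$ if
\[
h(y,r)-h(x,r)\le\Phi(y)-\Phi(x)\quad\text{for all }y\in T_{>0}.
\]

\begin{prop}\label{prop:indices}
The function $\log N$ has a subgradient at every point of $T_{>0}$. So does $(1-s)h(\cdot,q)+sh(\cdot,q')$, for any $q,q'\in P$ and $0<s<1$.
\end{prop}

\begin{proof}
Each of these functions $\Phi$ is a pointwise limit of $\frac1k\log F_k$, with nonzero $F_k\in R_k\cap\CA_+$. In the first case take $F_k=N^k$. In the second take $F_k=b_{\gamma_k}b_{\gamma'_k}$, where $\gamma_k,\gamma'_k\in\Gamma$ have total degree $k$, $\gamma_k/k\to(1-s)(q,1)$ and $\gamma'_k/k\to s(q',1)$.

Expand $F_k$ in the basis, and let $c_kb_{m_k}$ be the term that is largest at $x$. Then $c_kb_{m_k}(y)\le F_k(y)$ for all $y$, while $c_kb_{m_k}(x)\ge F_k(x)/\dim R_k$. Hence
\[
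\frac{b_{m_k}(y)}{b_{m_k}(x)}\le\dim R_k\cdot\frac{F_k(y)}{F_k(x)}.
\]
Since $\dim R_k=O(k^n)$, Lemma~\ref{lem:fekete} shows that any limit point $r\in P$ of $m_k/k$ is a subgradient of $\Phi$ at $x$.
\end{proof}

\subsection{Extension to the boundary}
Define $H:X_{\ge0}\times P\to[-\infty,0]$ by
\[
H(\xi,q)=\inf\Big\{\sum_it_i\log\beta_{\gamma_i}(\xi)\ \Big|\ (q,1)=\sum_it_i\gamma_i,\ t_i>0,\ \gamma_i\in\Gamma\Big\}.
\]
This function is convex in $q$.

\begin{prop}\label{prop:H}
\begin{enumerate}
\item We have $H(\pi(x),q)=h(x,q)-\log N(x)$ for $x\in T_{>0}$.
\item For each $q$, the map $H(\cdot,q):X_{\ge0}\to[-\infty,0]$ is continuous.
\item The function $H$ is upper semicontinuous on $X_{\ge0}\times P$.
\item We have $H(\xi,q)>-\infty$ if and only if $q\in P_\xi$. Moreover $P_\xi$ is nonempty.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The inequality $\ge$ follows from the definitions. For rational $q$, the reverse inequality follows by using the single element $\gamma=(kq,k)$ and letting $k\to\infty$. Any $q\in P$ is a convex combination of rational points of $P$ arbitrarily close to it. So the general case follows from the convexity of $H(\pi(x),\cdot)$ and the continuity of $h(x,\cdot)$.

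(2) As an infimum of continuous functions, $H(\cdot,q)$ is upper semicontinuous. It is lower semicontinuous by Lemma~\ref{lem:toric}(1).

(3) Let $(\xi_k,q_k)\to(\xi,q)$. Since $P$ is a polytope, we can write $q_k=(1-\e_k)q+\e_kq'_k$ with $q'_k\in P$ and $0<\e_k\to0$. Since $H\le0$, convexity gives $H(\xi_k,q_k)\le(1-\e_k)H(\xi_k,q)$. The right side tends to $H(\xi,q)$ by (2).

(4) Let $Q$ be the face of $P$ that contains $q$ in its relative interior. The elements of $\Gamma$ that occur in some expression $(q,1)=\sum t_i\gamma_i$ are exactly the $(m,d)$ with $m\in dQ$. If one of them is not in $\supp\xi$, then $H(\xi,q)=-\infty$. Otherwise $H(\xi,q)$ is finite by Lemma~\ref{lem:toric}(2). This proves the first statement.

Let $\mathbf 1=(1,\dots,1)$. If $r$ is a subgradient of $\log N$ at $x$, then
\[
H(\pi(x),r)\ge h(\mathbf 1,r)-\log N(\mathbf 1)\ge-\log N(\mathbf 1).
\]
By (3) and the compactness of $P$, we get $\max_qH(\xi,q)\ge-\log N(\mathbf 1)$ for every $\xi\in X_{\ge0}$.
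\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We introduce a space of convex functions in \S\ref{sec:legendre}. Each of them defines a correspondence between $X_{\ge0}$ and $P$. In \S\ref{sec:perturb} we show that a generic correspondence is the graph of a homeomorphism, and in \S\ref{sec:strata} we determine the images of the sets $X_\xi$.

\subsection{Legendre transforms}\label{sec:legendre}
We equip the spaces $C(X_{\ge0})$ and $C(P)$ of continuous real functions with the supremum norm. For $u\in C(X_{\ge0})$ and $w\in C(P)$, put
\[
u^*(q)=\max_{\xi\in X_{\ge0}}\big(H(\xi,q)-u(\xi)\big),\qquad w^*(\xi)=\max_{q\in P}\big(H(\xi,q)-w(q)\big).
\]
By Proposition~\ref{prop:H}, the maxima are attained and finite, and $u^*$ and $w^*$ are upper semicontinuous. Write $\tilde u=u\circ\pi+\log N$. Since $\pi(T_{>0})$ is dense, parts (1) and (2) of that proposition give
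\begin{equation}\label{eq:interior}
u^*(q)=\sup_{x\in T_{>0}}\big(h(x,q)-\tilde u(x)\big).
\end{equation}
So $u^*$ is lower semicontinuous, and so is $w^*$ by part (2). Thus $u^*\in C(P)$ and $w^*\in C(X_{\ge0})$.

Both transforms are $1$-Lipschitz, and $u^{**}\le u$, $w^{**}\le w$. Let
\[
\CC_X=\{u\mid u^{**}=u\},\qquad\CC_P=\{w\mid w^{**}=w\}.
\]
These are closed subsets of Banach spaces, and the transforms are mutually inverse isometries between them.

\begin{lem}\label{lem:convex}
The sets $\CC_X$ and $\CC_P$ are convex, and $0\in\CC_X$. A function $w\in C(P)$ lies in $\CC_P$ if and only if it is the pointwise supremum of a family of functions $h(x,\cdot)+c$, with $x\in T_{>0}$ and $c\in\BR$.
\end{lem}

\begin{proof}
By \eqref{eq:interior}, $r$ is a subgradient of $\tilde u$ at $x$ exactly when $H(\pi(x),r)-u^*(r)=u(\pi(x))$. By density and continuity, $u\in\CC_X$ if and only if $\tilde u$ has a subgradient at every point. So $0\in\CC_X$ by Proposition~\ref{prop:indices}. Suppose that $q,q'$ are subgradients of $\tilde u,\tilde u'$ at $x$. The same proposition gives a subgradient of $(1-s)h(\cdot,q)+sh(\cdot,q')$ at $x$, and this is also a subgradient of $(1-s)\tilde u+s\tilde u'$ at $x$. Hence $\CC_X$ is convex.

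Any $w\in\CC_P$ is a supremum of the stated form, by \eqref{eq:interior}. Conversely, $h(x,\cdot)+c\le w$ implies $h(x,\cdot)+c\le w^{**}$, so such a supremum lies in $\CC_P$. By Proposition~\ref{prop:points}, the function $(1-s)h(x,\cdot)+sh(x',\cdot)$ is a supremum of functions $h(p,\cdot)$. Hence $\CC_P$ is convex.
\end{proof}

For $u\in\CC_X$, define the \emph{contact set}
\[
Z_u=\{(\xi,q)\in X_{\ge0}\times P\mid H(\xi,q)=u(\xi)+u^*(q)\}.
\]
It projects onto $P$ by the definition of $u^*$, and onto $X_{\ge0}$ because $u=u^{**}$. We always have $H\le u+u^*$, and $H$ is upper semicontinuous. Therefore
\begin{equation}\label{eq:closed}
\{(u,\xi,q)\mid(\xi,q)\in Z_u\}\ \text{ is closed in }\ \CC_X\times X_{\ge0}\times P.
\end{equation}

\subsection{Generic contact sets}\label{sec:perturb}

\begin{lem}\label{lem:injP}
Let $u\in\CC_X$, $0<s<1$ and $u_s=(1-s)u\in\CC_X$. Then the projection $Z_{u_s}\to P$ is injective.
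\end{lem}

\begin{proof}
Suppose that $(\xi,q),(\xi',q)\in Z_{u_s}$ with $\xi\ne\xi'$. Choose $x_k,x'_k\in T_{>0}$ with $\pi(x_k)\to\xi$ and $\pi(x'_k)\to\xi'$. By Proposition~\ref{prop:H}(2), both $h(x_k,q)-\tilde u_s(x_k)$ and $h(x'_k,q)-\tilde u_s(x'_k)$ tend to $u_s^*(q)$.

Apply Proposition~\ref{prop:points} to $x_k,x'_k,q$ with equal weights, to obtain a point $p_k$. Since $\tilde u=\max_{r}(h(\cdot,r)-u^*(r))$, we have $\tilde u(p_k)\le\frac12(\tilde u(x_k)+\tilde u(x'_k))$. Moreover,
\[
N(p_k)\le\sqrt{N(x_k)N(x'_k)}\ \sum_{a\in A}\sqrt{\beta_a(\pi(x_k))\,\beta_a(\pi(x'_k))}.
\]
The sum tends to $\sum_a\sqrt{\beta_a(\xi)\beta_a(\xi')}$. This is less than $e^{-\delta}$ for some $\delta>0$, because $\xi$ and $\xi'$ are distinct points of the simplex. As $\tilde u_s=(1-s)\tilde u+s\log N$, we conclude that
\[
\liminf_k\big(h(p_k,q)-\tilde u_s(p_k)\big)\ge u_s^*(q)+s\delta.
\]
This contradicts \eqref{eq:interior}.
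\end{proof}

For the other projection we need a counterpart of $\log N$. Choose a dense sequence $y_1,y_2,\dots$ in $T_{>0}$, and numbers $\lambda_j>0$ so small that the series in
\[
g(q)=\log\sum_j\lambda_je^{h(y_j,q)}
\]
converges uniformly on $P$. For finitely many real numbers $a_j$, the number $\log\sum e^{a_j}$ is the maximum of $\sum t_j(a_j-\log t_j)$ over all probability vectors $(t_j)$. So $g$ is a supremum of convex combinations of the $h(y_j,\cdot)$ plus constants, and $g\in\CC_P$ by Lemma~\ref{lem:convex}.

\begin{lem}\label{lem:injX}
Let $w\in\CC_P$, $0<s<1$, $w_s=(1-s)w+sg\in\CC_P$ and $u=w_s^*$. Then the projection $Z_u\to X_{\ge0}$ is injective.
\end{lem}

\begin{proof}
Suppose that $(\xi,q),(\xi,q')\in Z_u$ with $q\ne q'$. Put $\Phi=\frac12(h(\cdot,q)+h(\cdot,q'))$. The function $h(\cdot,q)-h(\cdot,q')$ is continuous by Proposition~\ref{prop:H}. By Lemma~\ref{lem:separate}, it is therefore not constant on the $y_j$. The Cauchy--Schwarz inequality now gives
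\[
\log\sum_j\lambda_je^{\Phi(y_j)}=\tfrac12\big(g(q)+g(q')\big)-\delta\quad\text{with }\delta>0.
\]

Let $x\in T_{>0}$, and let $r$ be a subgradient of $\Phi$ at $x$, given by Proposition~\ref{prop:indices}. With $c=\Phi(x)-h(x,r)$, we have $h(\cdot,r)+c\le\Phi$ on $T_{>0}$. Hence
\[
g(r)+c\le\tfrac12\big(g(q)+g(q')\big)-\delta,\qquad w(r)+c\le\tfrac12\big(w(q)+w(q')\big),
\]
where the second inequality uses the description of $\CC_P$ in Lemma~\ref{lem:convex}. It follows that
\[
\tilde u(x)\ge h(x,r)-w_s(r)\ge\Phi(x)-\tfrac12\big(w_s(q)+w_s(q')\big)+s\delta.
\]
Subtract $\log N(x)$ and let $\pi(x)\to\xi$. Since $u^*=w_s$, Proposition~\ref{prop:H}(2) gives $u(\xi)\ge u(\xi)+s\delta$, which is absurd.
\end{proof}

For $j\ge1$, consider the set of $u\in\CC_X$ such that some fiber of $Z_u\to P$ has diameter at least $1/j$. It is closed by \eqref{eq:closed} and compactness. It has empty interior, as we see by letting $s\to0$ in Lemma~\ref{lem:injP}. By Lemma~\ref{lem:injX}, the same holds for the fibers of $Z_u\to X_{\ge0}$. The metric space $\CC_X$ is complete and nonempty. So Baire's theorem provides $u\in\CC_X$ for which both projections are bijective. Since $Z_u$ is compact, it is the graph of a homeomorphism $\mu:X_{\ge0}\to P$.

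\subsection{The strata}\label{sec:strata}
Keep this $u$, and let $\xi\in X_{\ge0}$. If $\eta\in X_\xi$, then $H(\eta,\mu(\eta))$ is finite, so $\mu(\eta)\in P_\eta\subset P_\xi$ by Proposition~\ref{prop:H}(4).

Conversely, let $q\in P_\xi$ and $\eta=\mu^{-1}(q)$. We show that $\eta\in X_\xi$. The function
\[
D=u+u^*(q)-H(\cdot,q):X_{\ge0}\to[0,\infty]
\]
is continuous, vanishes only at $\eta$, and is finite at $\xi$. Choose $x_k,x'_k\in T_{>0}$ with $\pi(x_k)\to\eta$ and $\pi(x'_k)\to\xi$. Fix $0<s<1$, and let $p_k$ be given by Proposition~\ref{prop:points} for $x_k,x'_k,s,q$. As in the proof of Lemma~\ref{lem:injP},
\[
D(\pi(p_k))\le(1-s)D(\pi(x_k))+sD(\pi(x'_k)).
\]
Both $H(\pi(x_k),q)$ and $H(\pi(x'_k),q)$ have finite limits, and $H\le0$. So there is $c>0$, independent of $k$, such that
\[
N(p_k)\ge e^{h(p_k,q)}\ge c\,N(x_k)^{1-s}N(x'_k)^s.
\]
Hence $\beta_\gamma(\pi(p_k))\le c^{-d}\beta_\gamma(\pi(x'_k))^s$ for all $\gamma=(m,d)\in\Gamma$. Any limit point of $\pi(p_k)$ therefore lies in $X_\xi$, and the value of $D$ there is at most $sD(\xi)$. As $s$ is arbitrary and $X_\xi$ is compact, $D$ has a zero on $X_\xi$. This zero is $\eta$, and Theorem~\ref{thm:main} follows.

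\begin{rem}
The homeomorphism $\mu$ depends on a generic choice. There is also a canonical map. By Lemma~\ref{lem:injP} with $u=0$, the function $H(\cdot,q)$ has a unique maximum point $\nu(q)$, and $\nu:P\to X_{\ge0}$ is a continuous surjection. For the monomial basis, $\nu$ is the inverse of the moment map $\sum_a\beta_a\,a$. We do not know whether $\nu$ is always injective.
\end{rem}

\section{Totally nonnegative cluster varieties}

\subsection{Theta functions}\label{sec:theta}
Consider a skew-symmetrizable seed of geometric type, with mutable variables $z_1,\dots,z_l$ and frozen variables $z_{l+1},\dots,z_n$. Let $\hat y_1,\dots,\hat y_l$ be the Laurent monomials whose exponents are the columns of the extended exchange matrix. Throughout this section we assume that these columns are linearly independent, and that the seed admits a reddening (green-to-red) sequence. Both conditions are invariant under mutation.

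Let $\CU$ be the upper cluster algebra over $\BR$, with the frozen variables inverted. Let $\overline\CU$ be the subalgebra of elements that are polynomial in the frozen variables. The image of $T_{>0}$ in $\Spec\CU$ does not depend on the seed. We use the following known results.

\smallskip
(a) {\it The algebra $\CU$ has a basis of theta functions $\vartheta_m=z^mF_m(\hat y_1,\dots,\hat y_l)$, $m\in M$, where $F_m$ is a polynomial with nonnegative integer coefficients and constant term $1$. The structure constants are nonnegative. As a set, the basis does not depend on the seed, and $\vartheta_m=z^m$ if $m_1,\dots,m_l\ge0$.} See \cite[Theorem~0.3 and Proposition~0.14]{GHKK} and \cite[Appendix~A]{Q}.

\smallskip
(b) {\it For $v\in\BZ^n$, we have $\val_v(\sum c_m\vartheta_m)=\min_{c_m\ne0}\val_v(\vartheta_m)$. Moreover $\val_v(\vartheta_m)=\tau_v(m)$, where $\tau_v:\BR^n\to\BR$ is the minimum of finitely many rational linear forms.} These are valuative independence and theta reciprocity, due to Cheung, Magee, Mandel and Muller \cite[Theorem~1.1]{CMMM}. Here $\tau_v$ is the tropicalization of a theta function of the dual seed. That function is a Laurent polynomial, because the dual seed also has a reddening sequence.

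\smallskip
(c) {\it The divisorial valuations along which $\omega=d\log z_1\wedge\dots\wedge d\log z_n$ has a pole are the $\val_v$ with $v$ primitive. Up to sign, $\omega$ does not depend on the seed, so neither does the set of valuations $\val_v$.} See \cite[\S1]{GHK} and \cite[\S2]{GHKK}.

\smallskip
Choose a total order on $M$ in which the exponents of the $\hat y_j$ are negative. By (a), the theta functions then form a positive basis.

\subsection{The ball theorem}\label{sec:ball}

\begin{defi}
Let $v_1,\dots,v_k\in\BZ^n$ and $a_1,\dots,a_k\in\BZ$. For $d\ge0$, put
\[
R_d=\{F\in\CU\mid\val_{v_i}(F)\ge-da_i\text{ for all }i\},\qquad R=\bigoplus_dR_d.
\]
If $R_0=\BR$ and $R\ne R_0$, we call $X=\Proj R$ a \emph{projective cluster variety}.
\end{defi}

By \S\ref{sec:theta}(c), this notion does not depend on the seed. There are two main classes of examples.

First, suppose that $\overline\CU$ is $\BZ_{\ge0}$-graded, with homogeneous cluster variables and with $\overline\CU_0=\BR$. Write $\deg z^m=\<\delta,m\>$. Then $\Proj\overline\CU$ is the projective cluster variety given by the conditions $\val_{\delta}\ge d$, $\val_{-\delta}\ge-d$ and $\val_{e_j}\ge0$ for $j>l$.

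Second, let $X$ be a normal projective variety containing $\Spec\CU$ as a dense open subset. Suppose that the complement is the support of an effective ample divisor $D=\sum a_iD_i$, and that $\omega$ has a pole along every $D_i$. We call such an $X$ an \emph{ample compactification}. By \S\ref{sec:theta}(c), it is a projective cluster variety, with $R_d=H^0(X,\mathcal O(dD))$.

\begin{thm}\label{thm:cluster}
\begin{enumerate}
\item If $X$ is a projective cluster variety, then $X_{\ge0}$ is homeomorphic to a closed ball of dimension $\dim X$.
\item If $X$ is an ample compactification, then the interior of this ball is $T_{>0}$.
\item The closure of $T_{>0}$ in $(\Spec\overline\CU)(\BR)$ is homeomorphic to the $n$-dimensional convex polyhedral cone $C=\{q\mid\tau_{e_j}(q)\ge0\text{ for all }j>l\}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By \S\ref{sec:theta}(b), the set $P=\{q\mid\tau_{v_i}(q)\ge-a_i\text{ for all }i\}$ is a rational convex polyhedron, and for $d\ge1$ the space $R_d$ is spanned by the $\vartheta_m$ with $m\in dP$. The lattice points of the recession cone of $P$ index a basis of $R_0=\BR$, so $P$ is bounded. Thus $P$ is a positive polytope, and Theorem~\ref{thm:main} applies. The Hilbert function of $R$ shows that $\dim P=\dim X$.

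For later use we record the form that Lemma~\ref{lem:toric}(3) takes here. Since $\tau_v$ is concave, $\val_v(N)=\min_P\tau_v$. So the supports of the points of $X_{\ge0}$ are the sets
\begin{equation}\label{eq:supp}
\{(m,d)\in\Gamma\mid\tau_v(m)=d\min\nolimits_P\tau_v\},\qquad v\in\BZ^n,
\end{equation}
and the corresponding set $P_\xi$ is the locus where $\tau_v|_P$ is minimal.

(2) The regular functions $z_i$ and $\vartheta_{-e_i}\ge z_i^{-1}$ show that $T_{>0}$ is closed in $(\Spec\CU)(\BR)$. So $X_{\ge0}-T_{>0}$ is the zero set of the basis element $b_{(0,1)}$, and $\mu$ maps it into the boundary of $P$. By invariance of domain, $\mu$ maps $T_{>0}$ into the interior.

(3) The cone $C$ contains $\BR_{\ge0}^n$, and its lattice points index a basis of $\overline\CU$. Let $a$ be a sufficiently divisible positive integer, and put
\[
P_0=\{q\mid\tau_{\pm e_i}(q)\ge-a\text{ for all }i\},\qquad P=C\cap P_0.
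\]
Then $P_0$ is a polytope with $0$ in its interior, and $P$ is the polytope of a projective cluster variety $X$. The open subset $b_{(0,1)}\ne0$ of $X$ is $\Spec\overline\CU$.

By Theorem~\ref{thm:main} and \eqref{eq:supp}, $\mu$ maps the zero set of $b_{(0,1)}$ onto the union of the minimum loci of the functions $\tau_v|_P$ with $\min_P\tau_v<0$. As $\tau_v$ is homogeneous, such a locus contains no point $q$ with $(1+\e)q\in P$ for some $\e>0$. So it lies in $\partial P_0$. Conversely, every point of $C\cap\partial P_0$ lies in such a locus with $v=\pm e_i$. Hence the closure of $T_{>0}$ in $(\Spec\overline\CU)(\BR)$ is homeomorphic to $C\cap(P_0-\partial P_0)$. A radial rescaling identifies this set with $C$.
\end{proof}

\subsection{An example}\label{sec:example}
The closure of a stratum need not be a ball. Take $l=2$, $n=3$ and the exchange relations
\[
z_1z_1'=z_2^3+z_3,\qquad z_2z_2'=z_1^3+z_3.
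\]
This seed is acyclic and of full rank, so $\CU=\BR[z_1,z_1',z_2,z_2',z_3^{\pm1}]$ by \cite[Corollary~1.19]{BFZ}. Put
\[
\zeta=\frac{z_1'z_2'-z_1^2z_2^2}{z_3}=\frac{z_1^3+z_2^3+z_3}{z_1z_2}.
\]
Then $z_1'=z_2\zeta-z_1^2$, $z_2'=z_1\zeta-z_2^2$ and $z_3=z_1z_2\zeta-z_1^3-z_2^3$. Hence $\overline\CU=\BR[z_1,z_2,\zeta]$. With the usual grading we have $X=\Proj\overline\CU=\mathbb P^2$, and $z_3=0$ is a nodal cubic.

The space $X_{\ge0}$ is the closure of the region $z_1,z_2>0$, $z_1z_2\zeta>z_1^3+z_2^3$. It is the disc bounded by the loop $[t:t^2:1+t^3]$, $0\le t\le\infty$, of the cubic. The points of the loop other than the node $[0:0:1]$ all have the same support, by Lemma~\ref{lem:toric}(3) with $v=e_3$. So there are three strata: an open disc, an open arc and a point. The closure of the arc is a circle, and this CW complex is not regular.

\subsection{Regularity theorem in finite type}

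\begin{thm}\label{thm:regular}
Suppose that the seed is of finite type. Then for any projective cluster variety $X$, the strata of $X_{\ge0}$ form a regular CW complex.
\end{thm}

\begin{proof}
There are finitely many seeds. The $g$-vector fans of the seed and of its dual are complete; see \cite[\S10]{Re} and \cite{FG}. This has two consequences. Every theta function is a cluster monomial, that is, it has the form $z^m$ with $m_1,\dots,m_l\ge0$ in some seed. Also, for each valuation $\val_v$ there is a seed in which it is nonnegative on all the $\hat y_j$.

The space $X_{\ge0}$ and its strata do not depend on the seed, although $P$ and $\mu$ do. Fix $\xi\in X_{\ge0}$, with stratum $S$, and fix a valuation that defines its support as in \eqref{eq:supp}. We use two different seeds.

\smallskip
(a) {\it There is a homeomorphism from $X_\xi$ onto a polytope $Q$ that sends $X_\xi-S$ into the boundary of $Q$.}
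\smallskip

Work in a seed in which the valuation, written $\val_v$, is nonnegative on the $\hat y_j$. Then $\tau_v(m)=\<v,m\>$ by \S\ref{sec:theta}(a). So $Q=P_\xi$ is a single face of $P$, and $\supp\xi=\{(m,d)\in\Gamma\mid m\in dQ\}$. If $\eta\in X_\xi-S$, then $P_\eta$ is a union of proper faces of $Q$. Thus (a) follows from Theorem~\ref{thm:main}.

\smallskip
(b) {\it The stratum $S$ is homeomorphic to $\BR^k$, where $k=\dim Q$.}
\smallskip

The number of elements of $\supp\xi$ of degree at most $d$ grows like $d^{k+1}$. Each of them indexes a cluster monomial of one of the finitely many seeds. By \eqref{eq:supp}, those belonging to a given seed are, in that seed, the lattice points of a finite union of rational polyhedral cones. So we can choose a seed and a rational polyhedral cone $\sigma\subset\BR^{n+1}$ of dimension $k+1$ whose lattice points $(m,d)$ all lie in $\supp\xi$ and satisfy $\vartheta_m=z^m$. These points generate a direct summand $\Lambda$ of $\BZ^{n+1}$ of rank $k+1$.

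Write the valuation as $\val_v$ in this seed. Let $\ini:R\to\BR[\BZ^{n+1}]$ send $F\in R_d$ to the sum of its terms of $v$-weight $d\min_P\tau_v$, placed in degree $d$. This is a ring homomorphism. By \S\ref{sec:theta}(b), its kernel $I$ is spanned by the $b_\gamma$ with $\gamma\notin\supp\xi$. So its image has transcendence degree $k+1$, and it contains the monomials indexed by $\sigma$. The image is therefore algebraic over $\BR[\Lambda]$. Since $\BR[\BZ^{n+1}]$ is a Laurent polynomial ring over $\BR[\Lambda]$, the image lies in $\BR[\Lambda]$.

It follows that $\BR[\Lambda]$ is the localization of $R/I$ at the monomials indexed by $\sigma$. Its degree zero part is the coordinate ring of a $k$-dimensional torus, which is open in $\Proj R/I$. Every point of $S$ lies in $\Proj R/I$ and is positive on these monomials, so it lies in the positive part of this torus. Conversely, every positive point of the torus has the form $\lim_{\e\to0}\pi(\e^vx)$ with $x\in T_{>0}$, so it lies in $S$ by Lemma~\ref{lem:toric}(3). This proves (b).

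By (b) and invariance of domain, the homeomorphism in (a) sends $S$ into the relative interior of $Q$, and hence onto it. So $X_\xi$ is a closed ball with interior $S$, and its boundary is a union of strata. There are finitely many strata, so the theorem follows.
\end{proof}

\section{Totally nonnegative flag varieties and string polytopes}

Let $G$ be a split, simply connected, simply-laced semisimple group with a pinning and Weyl group $W$. As in \cite{BH24}, we write $\CB=G/B^+$, and denote by $\CB_{v,w,>0}$ and $\CB_{v,w,\ge0}$ the cells of $\CB_{\ge0}$ and their closures. The closure $\CB_{v,w,\ge0}$ is the union of the cells $\CB_{v',w',>0}$ with $v\le v'\le w'\le w$ \cite{Ri}.

Fix $w\in W$ and a reduced word $\mathbf i$ for it, of length $n$. Let $\CB_w$ be the closed Schubert variety, and let $U_w^-=U^-\cap B^+\dot wB^+$, viewed as an open subset of $\CB_w$. The word $\mathbf i$ determines a seed $z_1,\dots,z_n$ of full rank for $\BR[U^-_w]$, consisting of generalized minors \cite{BFZ}. We use the following known results.

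\smallskip
(a) {\it The locus in $U_w^-$ where all the $z_i$ are positive is $U^-_{w,>0}=\CB_{e,w,>0}$} \cite{BZ}.

\smallskip
(b) {\it The dual canonical basis induces a basis $\{b_m\}_{m\in\BZ^n}$ of $\BR[U_w^-]$. It contains the cluster monomials, and $b_m/z^m$ is a polynomial in the $\hat y_j$ with constant term $1$} \cite{KKKO,KK}; see also \cite[\S5]{FO}. {\it Its structure constants are nonnegative integers} \cite[Theorem~14.4.13]{Lu93}.

\smallskip
(c) {\it For a dominant weight $\lambda$, there is a rational polytope $P$, unimodularly equivalent to the string polytope $\Delta_{\mathbf i}(\lambda)$, such that the $b_m$ with $m\in dP$ form the dual canonical basis of $H^0(\CB_w,\mathcal L_{d\lambda})$ for every $d$} \cite[Theorem~B and \S\S5--6]{FO}. Here $\mathcal L_{d\lambda}$ is trivialized over $U^-$ by its $U^-$-invariant section.

\begin{thm}\label{thm:flag}
Let $\lambda$ be regular dominant. There is a homeomorphism $\CB_{e,w,\ge0}\to\Delta_{\mathbf i}(\lambda)$ that carries every closed cell onto a union of faces. If $w$ is the longest element, it carries every totally nonnegative Springer fiber onto a union of faces.
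\end{thm}

\begin{proof}
For a suitable $a\in\BZ^n_{\ge0}$, the product $z^ab_m$ is a polynomial in the $z_i$, hence a combination of cluster monomials. So the Laurent coefficients of $b_m$ are structure constants, and $\{b_m\}$ is a positive basis by (b). By (a) and (c), $P$ is a positive polytope with $X=\CB_w$ and $X_{\ge0}=\CB_{e,w,\ge0}$.

For $y\le w$, the extremal weight section $p_y\in H^0(\CB_w,\mathcal L_\lambda)$ belongs to the dual canonical basis. On a cell $\CB_{v',w',>0}$, the sections $p_{v'}$ and $p_{w'}$ vanish nowhere, while $p_y=0$ unless $v'\le y\le w'$. Hence a closed cell $\CB_{v_1,w_1,\ge0}$ is the common zero set of the $p_y$ with $y\notin[v_1,w_1]$. The first statement now follows from Theorem~\ref{thm:main}. The second follows because a totally nonnegative Springer fiber is a closed union of cells \cite{Lu21}.
\end{proof}

\begin{rem}\label{rem:FS}
The same basis gives the Fomin--Shapiro conjecture, proved in \cite{He}, for simply-laced groups. Let $w\ne e$. The lattice points of the cone $\BR_{\ge0}P$ index a basis of $\BR[U^-\cap\CB_w]$. Grade this ring by height. The degree of $b_m$ is linear in $m$ and positive on the nonzero points of the cone, so the slice of the cone at height one is a positive polytope. The associated space $X_{\ge0}$ is the link $(\overline{U^-_{w,>0}}-\{1\})/\BR_{>0}$, which is thus a closed ball of dimension $n-1$. The cells indexed by $v<w$ lie in the zero set of $p_w$, hence in the boundary sphere. The top cell is homeomorphic to $\BR^{n-1}$, so it lies in the interior. Therefore the link is a regular CW complex.
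\end{rem}

\end{document}
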